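\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{enumitem}

\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{corollary}
\declaretheorem{claim}

\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\adj}{\operatorname{adj}}

\title{Fast Approximations for Rooted Connectivity\\ to Every Vertex of a Directed Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We study the problem of computing the connectivity from a root to every other vertex of a directed graph. For unweighted graphs with $m$ edges, we give randomized algorithms that find all of these edge connectivities, or all of these vertex connectivities, within a factor of $1+\eps$ in $m^{2-1/\omega+o(1)} = O(m^{1.579})$ time, and exactly in $O(m^{1.907})$ time. The first bound matches the one known for acyclic graphs. Both results come from a structural theorem: every weighted directed graph can be replaced by one with $m^{1+o(1)}$ edges and cycle rank $m^{o(1)}$ that preserves the minimum cut between every two sets of vertices within a factor of $1+\eps$. The recent DAG projections of \cite{hjs26} are fully acyclic, but lose a factor of $n^{o(1)}$.
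\end{abstract}

\section{Introduction}

Fix a directed graph $G=(V,E)$ on $n$ vertices and $m$ edges, possibly with positive edge weights. For $S \subseteq V$, let $\rho(S)$ be the total weight of the edges entering $S$. For disjoint $A,Z \subseteq V$, let
\[
  \lambda(A,Z) = \min\{\rho(S) : Z \subseteq S \subseteq V \setminus A\},
\]
which is also the value of a maximum flow from $A$ to $Z$. A \emph{root} $r \in V$ gives rise to three problems of increasing generality. The \emph{rooted connectivity} is the minimum of $\lambda(r,t)$ over all $t \neq r$. The \emph{rooted Steiner connectivity} is the minimum over a given set of terminals $t$. The \emph{single-source} problem asks for every value $\lambda(r,t)$. Each has a vertex version, in which $\lambda(r,t)$ is replaced by the maximum number $\kappa(r,t)$ of internally vertex-disjoint paths from $r$ to $t$. All of them can be solved with one maximum flow per sink, which now takes $m^{1+o(1)} n$ time in total \cite{ckl22}. The question is how much of this work the sinks can share.

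For rooted connectivity the answer is now known. The classical algorithms take $\tO(mn)$ time \cite{ho94}, or $\tO(mk)$ time in unweighted graphs of connectivity $k$ \cite{gabow95}. Quanrud \cite{quanrud21} obtained $(1+\eps)$-approximations for edge and vertex cuts in $\tO(n^2/\eps^2)$ time, and Cen et al.\ \cite{cln21} reduced the exact edge version to $\tO(\sqrt n)$ maximum flows. Approximations in almost linear time followed \cite{jlsw25,mosenzon25,quanrud25}, and Fleischmann, Li, Saranurak, and Wang \cite{flsw26} have just given an exact algorithm for edge cuts in $m^{1+o(1)}$ time. These algorithms depend on every vertex being a terminal and on only the smallest value being wanted.

Much less is known about the other two problems. For edge cuts in undirected graphs, a Gomory--Hu tree solves them in almost linear time \cite{alps23}. For directed graphs with polynomially bounded weights, Krauthgamer and Trabelsi \cite{kt18} showed that the exact single-source problem needs $m^{2-o(1)}$ time unless the strong exponential time hypothesis fails. For unweighted \emph{acyclic} graphs, Cheung, Lau, and Leung \cite{cll13} used network coding to compute $\min\{k,\lambda(r,t)\}$ for all $t$ in $O(mk^{\omega-1})$ time, where $\omega<2.372$ is the exponent of matrix multiplication \cite{adv25}. At most $m/k$ vertices have in-degree above $k$, so in combination with maximum flow this gives all the values in $m^{2-1/\omega+o(1)}$ time. In the presence of cycles, the algebraic algorithms invert a large matrix and take $O(m^\omega)$ time \cite{cll13}, or $\tO((kn)^\omega)$ time for values up to $k$ \cite{aj23}.

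The work closest to ours is that of Haeupler, Jiang, and Saranurak \cite{hjs26}. They construct an acyclic graph of size $m^{1+o(1)}$, called a DAG projection, that preserves every value $\lambda(A,Z)$ within a factor of $n^{o(1)}$. By running the algorithm of \cite{cll13} on it, they obtain $n^{o(1)}$-approximations of $\min\{k,\lambda(r,t)\}$ for all $t$ in $m^{1+o(1)}k^\omega$ time, for integer weights. Our aim is to reach the speed of the acyclic algorithm in general graphs while losing only a factor of $1+\eps$.

\subsection{Results.}

Graphs may have parallel edges, but have no loops or isolated vertices. Input weights are positive integers bounded by a polynomial in $m$. Throughout, $\eps \in (0,1)$ satisfies $1/\eps = m^{o(1)}$; for instance, it may be a constant or inverse polylogarithmic. A \emph{$(1+\eps)$-approximation} of $x$ is a number between $x$ and $(1+\eps)x$. All algorithms are Monte Carlo.\footnote{The notation $\tO(\cdot)$ suppresses polylogarithmic factors. Formally, $\omega \in (2,2.372)$ is any constant such that $p \times p$ matrices can be multiplied with $O(p^\omega)$ field operations.}

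\paragraph{Edge connectivity.}
Our main algorithmic result is the following.

\begin{restatable}{theorem}{ApxEC}
  \label{thm:apx}
  Let $G$ be an unweighted directed graph with root $r$. With high probability, $(1+\eps)$-approximations of $\lambda(r,t)$ for all $t \neq r$ can be computed in $m^{2-1/\omega+o(1)} = O(m^{1.579})$ total time.
\end{restatable}

A different choice of parameters in the same algorithm gives exact values.

\begin{restatable}{theorem}{ExactEC}
  \label{thm:exact}
  Let $G$ be an unweighted directed graph with root $r$. With high probability, the values $\lambda(r,t)$ for all $t \neq r$ can be computed exactly in $m^{(5\omega+1)/(2\omega+2)+o(1)} = O(m^{1.907})$ total time.
\end{restatable}

These bounds improve on one flow per sink when $m \leq n^{1.72}$ and $m \leq n^{1.1}$, respectively. They carry over to the Steiner problem: one further flow computation, to the terminal with the smallest reported value, gives a $(1+\eps)$-approximate or an exact minimum rooted Steiner cut.

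\paragraph{Vertex connectivity.}
The same bounds hold for vertex connectivity. Here undirected graphs are also of interest, since vertex cuts have no Gomory--Hu tree.

\begin{restatable}{corollary}{ApxVC}
  \label{cor:vertex}
  Let $G$ be an unweighted directed or undirected graph with root $r$. With high probability, the values $\kappa(r,t)$ for all $t \neq r$ can be $(1+\eps)$-approximated in $O(m^{1.579})$ time and computed exactly in $O(m^{1.907})$ time.
\end{restatable}

\paragraph{Weighted graphs.}
The first part of the next theorem improves the approximation factor of \cite{hjs26} from $n^{o(1)}$ to $1+\eps$, with the same running time. The second part places no bound on the connectivities. It gives a $(1+\eps)$-approximation for every sink that has a minimum cut with few edges.

\begin{restatable}{theorem}{Weighted}
  \label{thm:weighted}
  Let $G$ be an edge-weighted directed graph with root $r$, and let $k \in \mathbb{N}$. Each of the following can be computed for all $t \neq r$, with high probability, in $m^{1+o(1)}k^\omega$ total time.
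  \begin{enumerate}[label=(\alph*),nosep]
  \item A $(1+\eps)$-approximation of $\min\{k,\lambda(r,t)\}$.
  \item A value in $[\lambda(r,t),\infty]$ that is at most $1+\eps$ times the weight of any $(r,t)$-cut with at most $k$ edges.
  \end{enumerate}
\end{restatable}

We do not obtain a subquadratic approximation for \emph{all} sinks of an arbitrary weighted graph. As far as we know, that problem is open even in acyclic graphs.

\paragraph{Removing almost all cycles.}
Behind these algorithms is a structural result that involves no root and no bound on the cuts. The \emph{cycle rank} \cite{eggan63} of an acyclic graph is $0$. That of a strongly connected graph with at least one edge is one more than the least cycle rank obtained by deleting a vertex. That of any other graph is the maximum over its strongly connected components, which we call \emph{strong components}.

\begin{restatable}{theorem}{Structure}
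  \label{thm:structure}
  Let $G=(V,E)$ be an edge-weighted directed graph. In $m^{1+o(1)}$ time, with high probability, one can compute an edge-weighted directed graph $H$ with $m^{1+o(1)}$ edges and cycle rank $m^{o(1)}$, and a set $\Gamma$ with $V \times \Gamma \subseteq V(H)$, such that for all disjoint $A,Z \subseteq V$,
  \[
    \lambda_G(A,Z) \leq \lambda_H(A \times \Gamma, Z \times \Gamma) \leq (1+\eps)\lambda_G(A,Z).
  \]
\end{restatable}

In comparison with \cite{hjs26}, the approximation factor falls from $n^{o(1)}$ to $1+\eps$, but $H$ is not a DAG. We show that for network coding the remaining cycles cost only a subpolynomial factor.

\subsection{Key ideas.}

A standard way to remove cycles is to expand the graph in time \cite{acly00}. One takes $q$ copies of the vertex set, called \emph{sheets}, and lets each edge of a feedback edge set advance from one sheet to the next. The trouble is that flow runs off the last sheet. A path can contain $\Omega(n)$ feedback edges, so $q$ has to be very large. If the edges leaving the last sheet wrap around to the first, then every flow value is multiplied by exactly $q$, however small $q$ is. But then the cycles are back.

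We keep the wrapping edges and send all of them through one new vertex, a \emph{hub}. No flow is lost, and every cycle now passes through the hub. The hub does create connections that $G$ does not have, but only a $1/q$ fraction of the copies of each edge touch it. Suppose that the feedback edges are expanding, in the sense that one side of every cut contains at most $\beta$ times as many of their endpoints as the cut has edges. We put the hub on the other side, and the cut grows by a factor of at most $1+\beta/q$. This accounting resembles that of \cite{quanrud21}, where light auxiliary edges at the root add an error proportional to the small side of a cut. Attaching a star to an expanding set is a known device \cite{bblst25}. Here the star only closes up the sheets, and this is why its weight can be made negligible.

In general the feedback edges do not form a single expanding set. An expander hierarchy divides them among nested clusters, and each cluster needs its own hub. If all clusters share one time coordinate, then a strong component can contain too many hubs. If each of the $\Theta(\log m)$ levels has its own coordinate, then there are too many sheets. We therefore group the clusters by size into $L$ stages, much as clusters are classified by size in \cite{hjs26}, and give one coordinate to each stage. There are then $q^L$ sheets. Once the hubs of the later stages are deleted, a strong component has only about $m^{1/L}$ hubs of the current stage. Since $\beta$ is polylogarithmic, both quantities can be made subpolynomial.

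It remains to solve the linear system of a random network code in this graph. We use substitution between strong components, and eliminate the hubs within a component by dense linear algebra, as in nested dissection \cite{lrt79}. This handles every sink of connectivity at most $k$. As in \cite{quanrud21}, the final algorithm balances a method that is polynomial in $k$ against a number of flow computations that is inversely proportional to $k$.

\paragraph{Organization.}
Section~\ref{sec:cycles} constructs the nearly acyclic graph and proves Theorem~\ref{thm:structure}. Section~\ref{sec:algorithms} gives the algorithms and proves the other results.

\section{Removing almost all cycles}
\label{sec:cycles}

The construction has two steps. We first extract a family of clusters from an expander hierarchy. We then build the sheets and hubs, leaving the parameters free because the exact and approximate algorithms set them differently. Theorem~\ref{thm:structure} follows from one such setting.

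\paragraph{Clusters.}
We use the hierarchy of Jiang, Long, Saranurak, and Wang, which is built from the expander decomposition of Fleischmann, Li, and Li \cite{fll25}. A \emph{demand} is a function $D : V \times V \to \mathbb{R}_{\geq 0}$. It is \emph{routable with congestion $\gamma$} if one can simultaneously send $D(u,v)$ units of flow from $u$ to $v$, for all pairs, so that each edge $e$ carries at most $\gamma$ times its weight $w(e)$. For $F \subseteq E$, let $\deg_F(v)$ be the total weight of the edges of $F$ that enter or leave $v$.

\begin{lemma}[{\cite[Section 3]{jlsw25}}]
  \label{lem:hierarchy}
  Let $G=(V,E)$ be an edge-weighted directed graph. In $m^{1+o(1)}$ time one can compute sets $E_1,\dots,E_h$ with union $E$, where $h=O(\log m)$, such that with high probability the following holds for each $i$. Let $D$ be a demand that is positive only on pairs within a strong component of $G - \bigcup_{j>i}E_j$, and that satisfies $\sum_u (D(u,v)+D(v,u)) \leq \deg_{E_i}(v)$ for all $v$. Then $D$ is routable in $G$ with congestion $O(\log^4 m)$.
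\end{lemma}

(To apply the result of \cite{jlsw25} to a multigraph, merge parallel edges by adding their weights, and pad with isolated vertices so that the failure probability is polynomially small in $m$.)

The \emph{level} of an edge is the largest $i$ such that $E_i$ contains it. A \emph{cluster of level $i$} is a strong component of the subgraph formed by the edges of level at most $i$. Clusters of different levels are regarded as different even if they have the same vertices. A cluster $C$ of level $i$ \emph{owns} the set $B_C$ of edges of level $i$ with both ends in $C$. Each edge has at most one owner. We write $\vol_C(X) = \sum_{v \in X}\deg_{B_C}(v)$. The \emph{size} of $C$ is the sum of the unweighted in- and out-degrees in $G$ of its vertices, and is at most $2m$.

For $b \geq 1$, let $G_b$ be the graph obtained from $G$ by deleting every edge whose owner has size greater than $b$, and then adding an edge $(u,v)$ for all distinct $u,v$ that share a cluster of size at most $b$. This graph is used only in the analysis.

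\begin{lemma}
  \label{lem:clusters}
  There is an integer $\beta = O(\log^5 m)$, with $\beta \geq 2$, such that with high probability the clusters have the following properties.
  \begin{enumerate}[label=(\roman*),nosep]
  \item For all $S \subseteq V$, we have $\sum_C \min\{\vol_C(S),\vol_C(V \setminus S)\} \leq \beta\rho(S)$, where the sum is over all clusters.
  \item For all $b \geq 1$, every strong component of $G_b$ with at least two vertices is contained in a cluster of size at most $b$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  For (i), fix $S$ and a level $i$. In each cluster $C$ of level $i$, choose a demand from $C \setminus S$ to $C \cap S$ of total value $\min\{\vol_C(S),\vol_C(V \setminus S)\}$ in which each vertex $v$ sends or receives at most $\deg_{B_C}(v) \leq \deg_{E_i}(v)$. The clusters of level $i$ are disjoint, so Lemma~\ref{lem:hierarchy} applies to the sum of these demands. All of the flow has to enter $S$, so the total value is $O(\log^4 m)\rho(S)$. Summing over the $h$ levels gives (i).

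  For (ii), call an edge of $G$ \emph{retained} if it is not deleted in forming $G_b$. Consider a cluster $C$ of level $i$ and size at most $b$. It is strongly connected by edges of level at most $i$ with both ends in $C$. If such an edge has an owner, then the owner has level at most $i$ and meets $C$, so it is a subset of $C$ and has size at most $b$. Hence these edges are all retained. It follows that $G_b$ has the same strong components as the graph of retained edges.

  Let $X$ be one of these components, with $|X| \geq 2$. Among the retained edges with both ends in $X$, let $e$ have the largest level, say $i$. Then $X$ is strongly connected by edges of level at most $i$, so it lies in a cluster $C$ of level $i$. This cluster owns $e$. As $e$ is retained, $C$ has size at most $b$.
\end{proof}

\paragraph{Sheets and hubs.}
The next lemma is the main construction. The parameter $L$ is the number of stages, and $q$ is the length of each time coordinate. Cycles inside clusters of size at most $b$ are left alone.

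\begin{lemma}
  \label{lem:cover}
  Let $G=(V,E)$ be an edge-weighted directed graph. Let $L \geq 1$ and $q \geq 2$ be integers, and let $b \in [1,2m]$. Put $\Gamma = \{0,\dots,q-1\}^L$, $Q=q^L$, and $R=(2m/b)^{1/L}$. In $m^{1+o(1)}+O(LQm)$ time one can compute a directed graph $H$, whose vertex set is the disjoint union of $V \times \Gamma$ and sets of \emph{hubs} $P_1,\dots,P_L$, such that the following hold with high probability. We write $P_{>j} = \bigcup_{i>j}P_i$.
  \begin{enumerate}[label=(\roman*)]
  \item $H$ has at most $2Qm$ edges, and each has the weight of some edge of $G$. If $v$ has no incoming edges in $G$, then no vertex of $\{v\} \times \Gamma$ has an incoming edge in $H$.
  \item For all disjoint $A,Z \subseteq V$,
    \[
      Q\,\lambda_G(A,Z) \leq \lambda_H(A \times \Gamma, Z \times \Gamma) \leq (1+\beta/q)\,Q\,\lambda_G(A,Z).
    \]
  \item For $1 \leq j \leq L$, every strong component of $H-P_{>j}$ contains at most $hR$ hubs of $P_j$.
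  \item Every strong component of $H-P_{>0}$ has at most $b$ edges. If $b=1$, then $H-P_{>0}$ is acyclic.
  \end{enumerate}
\end{lemma}

\begin{proof}
  We call the elements of $\Gamma$ sheets, and write $x_{>j} = (x_{j+1},\dots,x_L)$ for $x \in \Gamma$. The graph $H$ is built as follows.
  \begin{enumerate}
  \item Compute the clusters. Let $b_j = bR^j$, so that $b_0=b$ and $b_L=2m$. A cluster has \emph{stage} $0$ if its size is at most $b_0$, and stage $j \geq 1$ if its size lies in $(b_{j-1},b_j]$.
  \item For each cluster $C$ of stage $j \geq 1$ that owns an edge, and each $y \in \{0,\dots,q-1\}^{L-j}$, put a hub $(C,y)$ in $P_j$.
  \item For each $e \in E$, define a permutation $\sigma_e$ of $\Gamma$. If $e$ has an owner of stage $j \geq 1$, then $\sigma_e$ adds $1$ modulo $q$ to coordinate $j$. Otherwise $\sigma_e$ is the identity.
  \item For each $e=(u,v) \in E$ and each $x \in \Gamma$, do the following. If $e$ has an owner $C$ of stage $j \geq 1$ and $x_j = q-1$, add the two \emph{hub edges}
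    \[
      (u,x) \to (C,x_{>j}) \to (v,\sigma_e(x)).
    \]
    Otherwise add the \emph{direct edge} $(u,x) \to (v,\sigma_e(x))$. Each added edge has weight $w(e)$.
  \end{enumerate}
  Property (i) and the running time are immediate. For the rest of the proof we assume that the conclusions of Lemma~\ref{lem:clusters} hold. The first two claims give (ii).

  \begin{claim}
    $\lambda_H(A \times \Gamma, Z \times \Gamma) \geq Q\,\lambda_G(A,Z)$.
  \end{claim}

  Let $f$ be a maximum flow from $A$ to $Z$ in $G$. Send $f(e)$ units along every edge of $H$ that was created from $e$. Hub edges are created in pairs, so flow is conserved at the hubs. For $e=(u,v)$, each vertex $(u,x)$ is the tail of exactly one edge created from $e$. Since $\sigma_e$ is a permutation, each vertex $(v,x)$ is the head of exactly one. Thus the net flow at every vertex $(v,x)$ equals the net flow of $f$ at $v$, and we have a feasible flow of $Q$ times the value of $f$.

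  \begin{claim}
    $\lambda_H(A \times \Gamma, Z \times \Gamma) \leq (1+\beta/q)\,Q\,\lambda_G(A,Z)$.
  \end{claim}

  Let $S$ attain $\lambda_G(A,Z)$. Let $S'$ consist of $S \times \Gamma$ together with all hubs of those clusters $C$ for which $\vol_C(S) \geq \vol_C(V \setminus S)$. A direct edge enters $S'$ only if it was created from an edge entering $S$. These edges have total weight at most $Q\rho(S)$.

  Now fix a cluster $C$ of positive stage. For each $e \in B_C$ and each endpoint $z$ of $e$, exactly $Q/q$ of the edges created from $e$ join a vertex of $\{z\} \times \Gamma$ and a hub of $C$. Such an edge crosses the cut only if its ends are on different sides. By our placement of the hubs, the crossing edges at the hubs of $C$ have total weight at most $(Q/q)\min\{\vol_C(S),\vol_C(V \setminus S)\}$. By Lemma~\ref{lem:clusters}(i), these terms sum to at most $(Q/q)\beta\rho(S)$. This proves the claim.

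  We turn to the strong components. Fix $j \in \{0,\dots,L\}$. Every vertex of $H-P_{>j}$ specifies coordinates $j+1,\dots,L$, because a hub of stage $i \leq j$ specifies coordinates $i+1,\dots,L$. We call these $L-j$ values the \emph{suffix} of the vertex.

  \begin{claim}
    \label{claim:project}
    Let $X$ be a strong component of $H-P_{>j}$ with at least two vertices, and let $U = \{v \in V : (v,x) \in X \text{ for some } x\}$. Then all vertices of $X$ have the same suffix, and $U$ is a nonempty subset of one strong component of $G_{b_j}$.
  \end{claim}

  A direct edge created from an edge whose owner has stage greater than $j$ increases one coordinate of the suffix by $1$ and keeps the others. The hub edges created from such edges have been deleted. All other edges of $H-P_{>j}$ preserve the suffix. Hence the suffix is constant on $X$, and no edge of the first kind has both ends in $X$. So each direct edge inside $X$ was created from an edge that is present in $G_{b_j}$. Next, no two hubs are adjacent, so $U$ is nonempty. If a walk in $X$ goes from $(u,x)$ through a hub to $(v,x')$, then $u$ and $v$ share a cluster of size at most $b_j$. In that case either $u=v$ or $(u,v)$ is an edge of $G_{b_j}$. Therefore walks in $X$ project to walks in $G_{b_j}$, which proves the claim.

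  For (iii), let $j \geq 1$. Since $hR \geq 1$, we may assume that the component $X$ has at least two vertices and contains a hub of $P_j$. Let $Y$ be the strong component of $G_{b_j}$ that contains $U$, and consider any hub $(C,y) \in X \cap P_j$. It has a neighbor in $X$, so $C$ meets $U$. As $C$ is strongly connected in $G_{b_j}$, we have $C \subseteq Y$. As $C$ owns an edge, $|Y| \geq 2$. By Lemma~\ref{lem:clusters}(ii), $Y$ lies in a cluster of size at most $b_j$. Clusters of the same level are disjoint, and clusters of stage $j$ have size greater than $b_j/R$. So $Y$ contains at most $hR$ clusters of stage $j$. Each of them has only one hub with the suffix of $X$, and (iii) follows.

  For (iv), apply Claim~\ref{claim:project} with $j=0$. A component with at least two vertices has the form $U \times \{x\}$, and its edges were created from distinct edges of $G$ with both ends in $U$. By Lemma~\ref{lem:clusters}(ii), $U$ lies in a cluster of size at most $b$, so there are at most $b$ of these edges. A cycle has at least two edges, so there is none when $b=1$.
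\end{proof}

\paragraph{Small cycle rank.}
We now balance the number of sheets against the number of hubs in a component. Set
\begin{equation}
  \label{eq:params}
  b=1, \qquad q = \lceil \beta/\eps \rceil, \qquad L = \left\lceil \sqrt{\log_2(2m)/\log_2 q}\, \right\rceil.
\end{equation}
Then $\beta/q \leq \eps$, and both $R$ and $Q/q$ are at most $2^{\sqrt{\log_2(2m)\log_2 q}}$. Since $q = m^{o(1)}$, we get $Q,R = m^{o(1)}$. For $\eps \geq 1/\log^{O(1)} m$, both are $2^{O(\sqrt{\log m \log\log m})}$.

\Structure*

\begin{proof}
  Apply Lemma~\ref{lem:cover} with the parameters \eqref{eq:params}, and divide all weights by $Q$. Properties (i) and (ii) give the size and the approximation. By (iv), $H-P_{>0}$ has cycle rank $0$. Deleting $p$ vertices lowers the cycle rank by at most $p$. So by (iii), applied to each strong component, the cycle rank of $H-P_{>j}$ exceeds that of $H-P_{>j-1}$ by at most $hR$. Thus $H$ has cycle rank at most $LhR = m^{o(1)}$.
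\end{proof}

\section{Rooted connectivity to every vertex}
\label{sec:algorithms}

The algorithm has three parts. The first extends the network coding algorithm of \cite{cll13} from acyclic graphs to graphs whose cycles can be removed in a few rounds. The second applies it to the graph of Lemma~\ref{lem:cover}, and handles all sinks of connectivity at most $k$. The third runs a maximum flow for each of the at most $m/k$ remaining sinks. The results for vertex connectivity and weighted graphs then follow by short reductions.

\paragraph{Network coding in nearly acyclic graphs.}
A \emph{$(d,s)$-tiering} of an unweighted directed graph assigns a \emph{tier} in $\{0,\dots,d\}$ to each edge, subject to two conditions. The edges of tier $0$ form an acyclic graph. For each $i \geq 1$, every strong component of the graph formed by the edges of tier at most $i$ contains at most $s$ edges of tier $i$.

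In the next proof, the rank formula and the use of a routing network to reduce degrees follow \cite{cll13}. We include their short proofs. The step that goes beyond the acyclic case is Claim~\ref{claim:solve}.

\begin{lemma}
  \label{lem:coding}
  Let $N$ be an unweighted directed graph with $M$ edges, given with a $(d,s)$-tiering, where $1 \leq d \leq M$. Let $\hat r$ be a vertex with no incoming edges and at most $s$ outgoing edges. Let $\mathcal{Z}$ be a family of disjoint vertex sets that do not contain $\hat r$. With high probability, the values $\lambda_N(\hat r,Z)$ for all $Z \in \mathcal{Z}$ can be computed in $\tO(d^2Ms^{\omega-1})$ total time.
\end{lemma}

\begin{proof}
  We first reduce the degrees. For a power of two $D \geq 2$, the Bene\v{s} network \cite{benes65} is an explicit acyclic graph with $O(D\log D)$ vertices of in- and out-degree $2$. It has $D$ dangling input edges and $D$ dangling output edges, and every bijection from inputs to outputs is realized by edge-disjoint paths. Replace each vertex $v \neq \hat r$ by the smallest such network that has enough inputs and outputs. Identify the incoming edges of $v$ with distinct inputs and its outgoing edges with distinct outputs, and drop the unused dangling edges. Call the result $N'$, and its edge set $E'$. Then $|E'| = O(M\log M)$.

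  Give the new edges tier $0$. Each Bene\v{s} network is acyclic, so every closed walk in $N'$ contracts to a nonempty closed walk in $N$ with the same original edges. Hence we have a $(d,s)$-tiering of $N'$.

  Call the edges leaving $\hat r$ \emph{source edges}. For $T \subseteq E'$, let $\nu(T)$ be the maximum number of edge-disjoint trails in $N'$ that begin with a source edge and end with an edge of $T$. For $Z \in \mathcal{Z}$, let $T_Z$ be the set of original edges whose head in $N$ lies in $Z$. Edge-disjoint paths of $N$ can be routed through the Bene\v{s} networks, and edge-disjoint trails of $N'$ contract to edge-disjoint trails of $N$. So $\nu(T_Z) = \lambda_N(\hat r,Z)$.

  Let $\Phi$ be the $E' \times E'$ matrix in which $\Phi_{e,f}$ is a distinct variable if the head of $f$ is the tail of $e$, and is $0$ otherwise. Each row has at most two nonzero entries. Every principal minor of $I-\Phi$ is a nonzero polynomial, because its constant term is $1$. Let $J$ be an $E' \times s$ matrix whose rows are distinct standard unit vectors at the source edges, and zero elsewhere. Define $X = (I-\Phi)^{-1}J$. Subscripts that are sets denote submatrices.

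  \begin{claim}
    \label{claim:rank}
    For every $T \subseteq E'$, we have $\rank X_T = \nu(T)$ over the field of rational functions.
  \end{claim}

  By Menger's theorem in the line graph, some set $Y$ of $\nu(T)$ edges meets every trail from a source edge to $T$. Let $W$ be the set of first edges of trails that avoid $Y$ and end in $T$. Then $T \subseteq W \cup Y$, the set $W$ contains no source edge, and every edge that immediately precedes an edge of $W$ lies in $W \cup Y$. From $X = \Phi X+J$ we obtain $X_W = (I-\Phi_{W,W})^{-1}\Phi_{W,Y}X_Y$. Thus the rows of $X_Y$ span those of $X_T$, and $\rank X_T \leq \nu(T)$.

  Conversely, take $\nu(T)$ edge-disjoint trails. Set the variables of their consecutive pairs of edges to $1$, and all other variables to $0$. Then $\det(I-\Phi)=1$, and the rows of $X$ at the last edges of the trails are distinct unit vectors. So some minor of order $\nu(T)$ of $(\adj(I-\Phi)J)_T$ is a nonzero polynomial. This proves the claim.

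  The algorithm substitutes independent uniformly random elements of a prime field of order $M^{\Theta(1)}$ for the variables. Consider $\det(I-\Phi)$, one minor as above for each $T_Z$, and the $O(d|E'|)$ principal minors of $I-\Phi$ that arise in the recursion below. The index sets of the latter depend only on the graph and its tiering. These are polynomially many nonzero polynomials of degree at most $|E'|^2$. If the field is large enough, then by the Schwartz--Zippel lemma they all remain nonzero with high probability. Assume that they do. Minors that vanish identically still vanish, so $\rank X_{T_Z} = \lambda_N(\hat r,Z)$ for every $Z \in \mathcal{Z}$.

  \begin{claim}
    \label{claim:solve}
    The matrix $X$ can be computed with $O(d^2|E'|s^{\omega-1})$ field operations.
  \end{claim}

  We describe a recursive procedure. It takes an index $i$, a set $F$ of edges of tier at most $i$, and a right-hand side with $c \geq s$ columns, and solves the system with matrix $I-\Phi_{F,F}$. Initially $i=d$, $F=E'$, and the right-hand side is $J$.

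  List the strong components of the graph formed by $F$ in topological order. For each component, list its internal edges as one block, followed by the edges that leave it as blocks of one edge each. In this order $I-\Phi_{F,F}$ is block lower triangular. We solve by forward substitution, in which the entries outside the diagonal blocks cost $O(|F|c)$ operations in total. The diagonal block of a single edge is $1$. If $i=0$, there are no other blocks.

  Now let $i \geq 1$, and consider the block of a strong component. Let $F_1$ be its edges of tier $i$, and let $F_0$ be its other edges. Then $p = |F_1| \leq s$. Using subscripts $0$ and $1$ for these two sets, the system for this block has the form
  \[
    U_0 = \Phi_{00}U_0 + \Phi_{01}U_1 + Y_0,
    \qquad
    U_1 = \Phi_{10}U_0 + \Phi_{11}U_1 + Y_1,
  \]
  where $U_0$ and $U_1$ are unknown. One recursive call on $F_0$, with index $i-1$ and $c+p$ columns, returns both $\Psi = (I-\Phi_{00})^{-1}\Phi_{01}$ and $Y_0' = (I-\Phi_{00})^{-1}Y_0$. The solution is then
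  \[
    U_1 = (I-\Phi_{11}-\Phi_{10}\Psi)^{-1}(Y_1+\Phi_{10}Y_0'),
    \qquad
    U_0 = Y_0' + \Psi U_1.
  \]
  The $p \times p$ Schur complement here is invertible, because the whole block and $I-\Phi_{00}$ are. If $p=0$, nothing needs to be done after the recursive call. Otherwise, the products with the sparse matrix $\Phi_{10}$ cost $O(pc)$ operations. We carry out the inversion and the other products in $p \times p$ blocks, using $O((|F_0|+p)\,c\,p^{\omega-2})$ operations.

  Thus a call costs $O(|F|\,c\,s^{\omega-2})$ operations apart from its recursive calls. The calls with a given index have disjoint edge sets, and we always have $c \leq (d+1)s$. Summing over the $d+1$ indices proves the claim.

  Finally, the rank of an $a \times s$ matrix can be found with $O(as^{\omega-1})$ operations \cite{imh82}. The sets $T_Z$ are disjoint, so all the ranks together cost $O(Ms^{\omega-1})$.
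\end{proof}

\paragraph{Sinks of small connectivity.}
We now combine Lemmas~\ref{lem:cover} and~\ref{lem:coding}. When only values up to $k$ are wanted, no hub has to carry more than $kQ$ units of flow. A component with few hubs can therefore be broken up by deleting few edges.

\begin{lemma}
  \label{lem:bounded}
  Let $G$ be an unweighted directed graph with root $r$, and let $k \in \mathbb{N}$. With high probability, the values $\min\{k,\lambda(r,t)\}$ for all $t \neq r$ can be
  \begin{enumerate}[label=(\alph*),nosep]
  \item $(1+\eps)$-approximated in $m^{1+o(1)}k^{\omega-1}$ time, and
  \item computed exactly in $m^{(\omega+1)/2+o(1)}k^\omega$ time, provided that $k \leq \sqrt m$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  We may assume that no edge enters $r$ and that $k \leq m$. Apply Lemma~\ref{lem:cover}, with parameters $L,q,b$ chosen below, to obtain an unweighted graph $H$. Let $K=kQ$. We turn $H$ into a graph $N$ as follows.
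  \begin{enumerate}
  \item Give tier $1$ to every edge inside a strong component of $H-P_{>0}$, and tier $0$ to every other edge of $H$.
  \item For each $j \geq 1$, split each hub $z \in P_j$ into a vertex $z^-$ that takes its incoming edges and a vertex $z^+$ that takes its outgoing edges. Add $\min\{K,\deg^-(z)\}$ parallel edges of tier $j+1$ from $z^-$ to $z^+$, where $\deg^-(z)$ is the in-degree of $z$.
  \item Merge $\{r\} \times \Gamma$ into one vertex. Add a new vertex $\hat r$ with $K$ parallel edges of tier $0$ to the merged vertex.
  \end{enumerate}
  The graph $N$ has $O(Qm)$ edges.

  \begin{claim}
    The tiers form an $(L+1,s)$-tiering of $N$, where $s = \lceil b+hRK \rceil$.
  \end{claim}

  By Lemma~\ref{lem:cover}(i), no cycle passes through $\hat r$ or the merged vertex. Fix $j \geq 0$, and consider the edges of tier at most $j+1$. In this subgraph, the two halves of a hub of $P_{>j}$ are a sink and a source. So its closed walks contract to closed walks of $H-P_{>j}$. For $j \geq 1$, Lemma~\ref{lem:cover}(iii) shows that each strong component has at most $hRK$ edges of tier $j+1$. For $j=0$, Lemma~\ref{lem:cover}(iv) shows that each has at most $b$ edges of tier $1$. Lastly, every edge on a cycle of $H-P_{>0}$ has tier $1$, so the edges of tier $0$ form an acyclic graph. This proves the claim.

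  Let $Z_t = \{t\} \times \Gamma$ for $t \in V$. A family of at most $K$ edge-disjoint simple paths in $H$ passes through a hub $z$ at most $\min\{K,\deg^-(z)\}$ times. Conversely, flows in $N$ contract to flows in $H$. Hence
  \[
    \lambda_N(\hat r,Z_t) = \min\{K,\lambda_H(Z_r,Z_t)\} \qquad \text{for all } t \neq r.
  \]
  Since $K \leq s$, we can compute all of these values by Lemma~\ref{lem:coding}. Let $\mu(t) = \lambda_N(\hat r,Z_t)/Q$. By Lemma~\ref{lem:cover}(ii),
  \begin{equation}
    \label{eq:estimate}
    \min\{k,\lambda_G(r,t)\} \leq \mu(t) \leq (1+\beta/q)\min\{k,\lambda_G(r,t)\}.
  \end{equation}
  The total time is
  \begin{equation}
    \label{eq:time}
    m^{1+o(1)} + \tO\bigl(L^2\,Q\,m\,(b+RkQ)^{\omega-1}\bigr).
  \end{equation}

  For (a), use the parameters \eqref{eq:params}. Then $\beta/q \leq \eps$, $b=1$, and $L,Q,R = m^{o(1)}$. So \eqref{eq:estimate} gives the approximation, and \eqref{eq:time} is $m^{1+o(1)}k^{\omega-1}$.

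  For (b), take $L=1$, $q=\beta k+1$, and $b=k\sqrt m$. The additive error in \eqref{eq:estimate} is at most $\beta k/q<1$, so $\lfloor \mu(t) \rfloor$ is the exact value. Here $Q=\tO(k)$ and $R = 2\sqrt m/k$, so $b+RkQ = \tO(k\sqrt m)$. Then \eqref{eq:time} is $m^{1+o(1)}k(k\sqrt m)^{\omega-1} = m^{(\omega+1)/2+o(1)}k^\omega$.
\end{proof}

\paragraph{Edge connectivity to every vertex.}
In an unweighted graph, $\lambda(r,t)$ is at most the in-degree of $t$. So Lemma~\ref{lem:bounded} handles every vertex of in-degree at most $k$. There are at most $m/k$ other vertices. A maximum flow takes $m^{1+o(1)}$ time with high probability \cite{ckl22}, so we can find their exact connectivities in $m^{2+o(1)}/k$ time. It remains to choose $k$.

\ApxEC*

\begin{proof}
  With Lemma~\ref{lem:bounded}(a), the total time is $m^{1+o(1)}(k^{\omega-1}+m/k)$. Take $k = \lceil m^{1/\omega} \rceil$.
\end{proof}

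\ExactEC*

\begin{proof}
  With Lemma~\ref{lem:bounded}(b), the total time is $m^{o(1)}(m^{(\omega+1)/2}k^\omega+m^2/k)$. Take $k = \lfloor m^\delta \rfloor$, where $\delta = (3-\omega)/(2\omega+2) < 1/2$. Both terms then have exponent $2-\delta = (5\omega+1)/(2\omega+2)$.
\end{proof}

\paragraph{Vertex connectivity to every vertex.}
The usual splitting of vertices keeps the graph unweighted, so both theorems carry over.

\ApxVC*

\begin{proof}
  If $G$ is undirected, replace each edge by two opposite edges. Split each vertex $v$ into $v^-$ and $v^+$, joined by one edge $(v^-,v^+)$, and replace each edge $(u,v)$ by $(u^+,v^-)$. The new graph has $O(m)$ edges. Families of edge-disjoint simple paths from $r^+$ to $t^-$ correspond to families of internally vertex-disjoint paths from $r$ to $t$. Hence $\kappa(r,t) = \lambda(r^+,t^-)$, and we apply Theorems~\ref{thm:apx} and~\ref{thm:exact} with root $r^+$.
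\end{proof}

\paragraph{Weighted graphs.}
We reduce to the unweighted case by truncating and rounding the weights.

\Weighted*

\begin{proof}
  We may assume that $k$ is at most the total weight, and so is polynomial in $m$.

  For (a), replace each edge $e$ by $\min\{k,w(e)\}$ parallel unweighted edges. This preserves $\min\{k,\lambda(r,t)\}$ and gives at most $mk$ edges. Now apply Lemma~\ref{lem:bounded}(a).

  For (b), let $\eta=\eps/3$ and $k' = \lfloor 6k/\eta \rfloor+1$. Let $\tau$ range over the $O(\log m)$ integer powers of two between $\eta/(2k)$ and the total weight. For each $\tau$, apply (a) with error $\eta$ and bound $k'$ to the weights $\lceil w(e)/\tau \rceil$, and let $\mu_\tau(t)$ be the resulting estimate. For each $t$, output the minimum of $\tau\mu_\tau(t)$ over all $\tau$ with $\mu_\tau(t)<k'$, or $\infty$ if there is no such $\tau$. This takes $m^{1+o(1)}k^\omega$ time.

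  If $\mu_\tau(t)<k'$, then $\mu_\tau(t)$ is at least the connectivity under the rounded weights, which is at least $\lambda(r,t)/\tau$. So the output is at least $\lambda(r,t)$.

  Now consider an $(r,t)$-cut with at most $k$ edges and weight $c$. If $c=0$, then every estimate is $0$. Otherwise, one of the values $\tau$ satisfies $\eta c/(2k) < \tau \leq \eta c/k$. For this $\tau$, the rounded weight of the cut is at most $c/\tau+k \leq 3k/\eta$. Therefore $\mu_\tau(t) \leq (1+\eta)(c/\tau+k) < k'$. The output is then at most $(1+\eta)(c+k\tau) \leq (1+\eta)^2c \leq (1+\eps)c$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{alps23} A.~Abboud, J.~Li, D.~Panigrahi, and T.~Saranurak. All-pairs max-flow is no harder than single-pair max-flow: Gomory--Hu trees in almost-linear time. In \emph{FOCS}, 2023.

\bibitem{acly00} R.~Ahlswede, N.~Cai, S.-Y.~R. Li, and R.~W. Yeung. Network information flow. \emph{IEEE Trans.\ Inf.\ Theory}, 46(4):1204--1216, 2000.

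\bibitem{aj23} S.~Akmal and C.~Jin. An efficient algorithm for all-pairs bounded edge connectivity. In \emph{ICALP}, 2023.

\bibitem{adv25} J.~Alman, R.~Duan, V.~Vassilevska Williams, Y.~Xu, Z.~Xu, and R.~Zhou. More asymmetry yields faster matrix multiplication. In \emph{SODA}, 2025.

\bibitem{benes65} V.~E. Bene\v{s}. \emph{Mathematical Theory of Connecting Networks and Telephone Traffic}. Academic Press, 1965.

\bibitem{bblst25} A.~Bernstein, J.~Blikstad, J.~Li, T.~Saranurak, and T.-W. Tu. Combinatorial maximum flow via weighted push-relabel on shortcut graphs. In \emph{FOCS}, 2025.

\bibitem{cln21} R.~Cen, J.~Li, D.~Nanongkai, D.~Panigrahi, K.~Quanrud, and T.~Saranurak. Minimum cuts in directed graphs via partial sparsification. In \emph{FOCS}, 2021.

\bibitem{ckl22} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. In \emph{FOCS}, 2022.

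\bibitem{cll13} H.~Y. Cheung, L.~C. Lau, and K.~M. Leung. Graph connectivities, network coding, and expander graphs. \emph{SIAM J.\ Comput.}, 42(3):733--751, 2013.

\bibitem{eggan63} L.~C. Eggan. Transition graphs and the star-height of regular events. \emph{Michigan Math.\ J.}, 10(4):385--397, 1963.

\bibitem{fll25} H.~Fleischmann, G.~Z. Li, and J.~Li. Improved directed expander decompositions. arXiv:2507.09729, 2025.

\bibitem{flsw26} H.~Fleischmann, J.~Li, T.~Saranurak, and B.~Wang. Directed global minimum cut in almost-linear time. arXiv:2610.10898, 2026.

\bibitem{gabow95} H.~N. Gabow. A matroid approach to finding edge connectivity and packing arborescences. \emph{J.\ Comput.\ Syst.\ Sci.}, 50(2):259--273, 1995.

\bibitem{hjs26} B.~Haeupler, Y.~Jiang, and T.~Saranurak. DAG projections: Reducing distance and flow problems to DAGs. arXiv:2604.04752, 2026.

\bibitem{ho94} J.~Hao and J.~B. Orlin. A faster algorithm for finding the minimum cut in a directed graph. \emph{J.\ Algorithms}, 17(3):424--446, 1994.

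\bibitem{imh82} O.~H. Ibarra, S.~Moran, and R.~Hui. A generalization of the fast LUP matrix decomposition algorithm and applications. \emph{J.\ Algorithms}, 3(1):45--56, 1982.

\bibitem{jlsw25} Y.~Jiang, Y.~Long, T.~Saranurak, and B.~Wang. Approximating directed minimum cut and arborescence packing via directed expander hierarchies. arXiv:2512.05300, 2025.

\bibitem{kt18} R.~Krauthgamer and O.~Trabelsi. Conditional lower bounds for all-pairs max-flow. \emph{ACM Trans.\ Algorithms}, 14(4), 2018.

\bibitem{lrt79} R.~J. Lipton, D.~J. Rose, and R.~E. Tarjan. Generalized nested dissection. \emph{SIAM J.\ Numer.\ Anal.}, 16(2):346--358, 1979.

\bibitem{mosenzon25} R.~Mosenzon. Almost-optimal approximation algorithms for global minimum cut in directed graphs. arXiv:2512.09080, 2025.

\bibitem{quanrud21} K.~Quanrud. Fast approximations for rooted connectivity in weighted directed graphs. arXiv:2104.06933, 2021.

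\bibitem{quanrud25} K.~Quanrud. Approximating directed connectivity in almost-linear time. arXiv:2512.00176, 2025.

\end{thebibliography}

\end{document}
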